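\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Uniform regularity and vanishing dissipation limit for current-vortex sheets of the incompressible MHD equations in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two-dimensional incompressible MHD equations with viscosity and resistivity of order $\e$. The data are regular along the magnetic field lines, but may vary by $O(1)$ across layers of width $\sqrt\e$. If these variations are sub-Alfv\'enic, the solutions satisfy conormal and $L^\infty$ bounds on a time interval independent of $\e$. The proof uses the fact that the total pressure and the normal components have weaker layers than the tangential components. It follows that curved current-vortex sheets are vanishing dissipation limits, with no analyticity assumption. In magnetic flux coordinates the $L^2$ rate is $\e^{1/4}$, which is sharp, and the internal layer is described in $L^\infty$. We also obtain local existence and uniqueness for the ideal system with data that are only bounded across the field lines.

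\medskip
\noindent AMS: 35Q35, 35B25, 76W05, 76D10
\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the incompressible magnetohydrodynamic (MHD) equations
\begin{equation}\label{mhd}
\begin{cases}
\p_tv^\e+v^\e\cdot\nabla v^\e-H^\e\cdot\nabla H^\e+\nabla q^\e=\e\Delta v^\e,\\
\p_tH^\e+v^\e\cdot\nabla H^\e-H^\e\cdot\nabla v^\e=\kappa\e\Delta H^\e,\\
\dv v^\e=\dv H^\e=0,
\end{cases}
\qquad (x,y)\in\T^2,\ t>0,
\end{equation}
where $\T=\R/\mathbb Z$. The unknowns are the velocity $v^\e$, the magnetic field $H^\e$ and the total pressure $q^\e$. The viscosity is $\e\in(0,1]$, and $\kappa>0$ is the fixed ratio of resistivity to viscosity. Setting $\e=0$ gives the ideal system
\begin{equation}\label{ideal}
\begin{cases}
\p_tv+\dv(v\otimes v-H\otimes H)+\nabla q=0,\\
\p_tH+\dv(H\otimes v-v\otimes H)=0,\qquad \dv v=\dv H=0.
\end{cases}
\end{equation}
A \emph{current-vortex sheet} is a piecewise regular weak solution of \eqref{ideal} in which the tangential parts of $v$ and $H$ jump across moving curves. On these curves
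\begin{equation}\label{jump}
v^\pm\cdot n=\text{normal speed of the curve},\qquad H^\pm\cdot n=0,\qquad q^+=q^-.
\end{equation}
We ask whether such a solution is a limit of solutions of \eqref{mhd}.

The difficulty of an inviscid limit depends on the layer that the viscosity creates. Layers of small amplitude can be treated by uniform conormal estimates. Masmoudi and Rousset \cite{MR} did this for incompressible fluids with the Navier boundary condition. Wang, Xin and Yong \cite{WXY} treated compressible fluids, and observed that the pressure has a weaker layer than the velocity. See \cite{MRS,GPWY} for later uses of the method, and \cite{Sueur} for the weak internal layer at the edge of a vortex patch.

Layers of amplitude one are understood for multidimensional shocks satisfying a spectral stability condition \cite{GMWZ}; see also the recent work \cite{CCVW} on planar shocks. These layers are non-characteristic. Characteristic layers of amplitude one are much less stable. The Prandtl expansion holds for analytic data \cite{SC} and is unstable in Sobolev spaces \cite{Grenier}. The results of \cite{BP,CLS} on thin vortex layers also require analyticity.

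A tangential magnetic field can suppress this instability. By Syrovatskii's criterion \cite{Syr}, a planar sheet in two dimensions is linearly stable when
\begin{equation}\label{syr}
|v^+-v^-|^2<2\big(|H^+|^2+|H^-|^2\big),
\end{equation}
and is violently unstable when the reverse strict inequality holds. For ideal fluids in three dimensions, compressible sheets were constructed in \cite{CW,Tr2}. In the incompressible case, a priori estimates were obtained by Coulombel, Morando, Secchi and Trebeschi \cite{CMST}, and local well-posedness by Sun, Wang and Zhang \cite{SWZ}. On the viscous side, the closest work is that of Liu, Xie and Yang \cite{LXY1,LXY2}. They justified the Prandtl expansion for two-dimensional MHD in Sobolev spaces when the tangential field does not vanish at a wall.

The layer in \cite{LXY1,LXY2} lies along a fixed flat boundary, where the normal velocity and the perturbation of the flux function vanish. A sheet moves freely, and displacing it by $\sqrt\e$ already changes the solution by $O(1)$. We are not aware of a result that obtains non-planar current-vortex sheets of finite regularity as limits of \eqref{mhd}. The purpose of this paper is to prove one, by uniform estimates rather than by an asymptotic expansion.

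\medskip

We assume that $H_1>0$ and that $H$ has mean $(1,0)$. For a sheet that is a graph over $\T$, the mean of $H_2$ vanishes automatically, and that of $H_1$ can be normalized by scaling. Write $H=(\p_y\psi,-\p_x\psi)$, where $\psi-y$ is periodic and
\begin{equation}\label{psi}
\p_t\psi+v\cdot\nabla\psi=\kappa\e\Delta\psi.
\end{equation}
The \emph{flux coordinates} $(x,z)\in\T^2$ are given by $z=\psi(t,x,y)$, or equivalently $y=Y(t,x,z)$. Put
\[
\Phi(t,x,z)=(t,x,Y(t,x,z)),\qquad W=(u,B)=(v,H)\circ\Phi,\qquad P=q\circ\Phi .
\]
From now on $\p=(\p_x,\p_z)$ is the gradient in flux coordinates. The following quantities are smooth functions of $W\in\{B_1>0\}$:
\[
h=\frac1{B_1},\qquad r=\frac{B_2}{B_1},\qquad N=u_2-ru_1,\qquad f=(hu_1,N),\qquad g=(-h,r),
\]
\[
J=\begin{pmatrix}h&0\\-r&1\end{pmatrix},\qquad
\cA=\begin{pmatrix}u_1I&-B_1I\\-B_1I&u_1I\end{pmatrix}.
\]
Let $\cK=\operatorname{diag}(I,\kappa I)$, $\nabla^W=h^{-1}J^{T}\p$ and $\Delta^W=\nabla^W\cdot\nabla^W$. We show in Section 2 that \eqref{mhd} becomes
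\begin{equation}\label{sys}
\begin{cases}
\p_tW+\cA(W)\p_xW+(\nabla^WP,0)=\cV^\e(W):=\e\cK\Delta^WW-w\,\p_zW,\\
\p\cdot f(W)=\p\cdot g(W)=0,\\
\p_xY=r,\qquad \p_zY=h,\qquad \p_tY=N-hw,
\end{cases}
\end{equation}
where $w=\kappa\e(\nabla^W_2B_1-\nabla^W_1B_2)$.

Set $\delta=\sqrt\e$, $Z_1=\p_x$, $Z_2=\delta\p_z$ and $D=\delta\p=(\delta Z_1,Z_2)$. Let $\|\cdot\|$ be the norm of $L^2(\T^2)$. We use a global and a uniformly local conormal norm,
\[
\|F\|_j^2=\sum_{|\alpha|\le j}\|Z^\alpha F\|^2,\qquad
[F]_j^2=\sup_{z_0\in\R}\ \sum_{|\alpha|\le j}\frac1\delta\int_{|z-z_0|<\delta}\int_\T|Z^\alpha F|^2\,dx\,dz .
\]
Both remain bounded for a transition of size one and width $\delta$. Finally, given a Lipschitz function $c=c(x,z)$, put
\begin{equation}\label{lambda}
\lambda(W)=\frac{u_1-c}{B_1}=f_1+c\,g_1,\qquad\qquad \lambda_*=\frac{2\sqrt\kappa}{1+\kappa}\le1 .
\end{equation}
Thus $|\lambda|$ is the Alfv\'en Mach number in a frame moving with speed $c$. Since $c$ is any Lipschitz function, a bound on $|\lambda|$ restricts only the rapid variations of the velocity.

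Our first result is the following.

\begin{theorem}[Uniform regularity]\label{thm1}
Let $m\ge11$, $M_0\ge1$ and $0\le\lambda_0<\lambda_*$. There are $T_0,C_1>0$, depending only on $m,M_0,\lambda_0,\kappa$, with the following property. Let $\e\in(0,1]$. Let $(v_0^\e,H_0^\e)$ be smooth and divergence free, with $H_0^\e$ of mean $(1,0)$. Suppose that $H^\e_{0,1}\ge1/M_0$ and that, for some $c$ with $\|c\|_{W^{1,\infty}}\le M_0$,
\begin{equation}\label{data}
\|W_0^\e\|_m+[W_0^\e]_{m-3}\le M_0,\qquad |\lambda(W_0^\e)|\le\lambda_0 .
\end{equation}
Then on $[0,T_0]$ the solution of \eqref{mhd} satisfies $H_1^\e\ge1/(2M_0)$, $|\lambda(W^\e)|\le(\lambda_0+\lambda_*)/2$, and
\begin{equation}\label{unif}
\sup_{[0,T_0]}\Big(\|W^\e\|_m+[W^\e]_{m-3}+[\p P^\e]_{m-3}+\|\p_tW^\e\|_{L^\infty}\Big)+\e\int_0^{T_0}\|\p W^\e\|_m^2\,dt\le C_1 .
\end{equation}
\end{theorem}

\begin{remark}
The velocity gradient is in general of size $\e^{-1/2}$, while \eqref{unif} bounds the full gradient of the pressure in $L^\infty$. The normal velocity $N$ and the slope $r$ of the field lines are also uniformly Lipschitz, by the constraints in \eqref{sys}.
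\end{remark}

We turn to the ideal system. A \emph{laminated datum} is a pair $(Y_0,W_0)$ such that $Y_0-z$ is Lipschitz on $\T^2$ and
\[
\inf B_{0,1}>0,\qquad \p Y_0=(r,h)(W_0),\qquad \p\cdot f(W_0)=0,\qquad \p_x^jW_0\in L^\infty\quad(0\le j\le m).
\]
No regularity in $z$ is required of $W_0$. A \emph{laminated solution} is a solution $(Y,W,P)$ of \eqref{sys} with $\e=0$ such that $\inf B_1>0$ and $W,\p_tW,\p_xW,\p P\in L^\infty$. The constraints are understood in the sense of distributions.

\begin{theorem}[Ideal system]\label{thm2}
Let $m\ge11$. Let $(Y_0,W_0)$ be a laminated datum with $\|\lambda(W_0)\|_{L^\infty}<1$ for some Lipschitz $c$. Then there is a laminated solution on some interval $[0,T_1]$, and it is the only one with this datum, up to a function of time in $P$. It defines a weak solution $(v,H,q)=(W,P)\circ\Phi^{-1}$ of \eqref{ideal}. Moreover $\p_x^j(W,\p P)\in L^\infty$ for $j\le m-5$, and for almost all $z,z'$,
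\begin{equation}\label{trans}
\sup_{[0,T_1]}\|W(t,\cdot,z)-W(t,\cdot,z')\|_{H^1(\T)}\le C\big(\|W_0(\cdot,z)-W_0(\cdot,z')\|_{H^1(\T)}+|z-z'|\big).
\end{equation}
\end{theorem}

The viscous data are obtained by smoothing on the scale of the layer. Fix a smooth $\chi\ge0$ of integral one, supported in the unit disc and even in each variable, and put $\chi_\delta=\delta^{-2}\chi(\cdot/\delta)$. The map $W\mapsto(f,g)$ is a diffeomorphism of $\{B_1>0\}$ onto $\{g_1<0\}$. We may therefore define
\begin{equation}\label{moll}
Y_0^\e=\chi_\delta*Y_0,\qquad (f,g)(W_0^\e)=\chi_\delta*(f,g)(W_0).
\end{equation}

A \emph{sheet datum} is a divergence free pair $(v_0,H_0)$ which is smooth up to the boundary in each of the regions cut out by finitely many disjoint smooth graphs $\Gamma_i$ over $\T$. We require that $H_0^\pm$ be tangent to each $\Gamma_i$, that $\inf H_{0,1}>0$, and that $H_0$ have mean $(1,0)$. Then $\Gamma_i$ is a level set $\{\psi_0=z_i\}$, and $W_0$ is smooth on the closed strips between the lines $z=z_i$. In particular the datum is laminated.

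\begin{theorem}[Vanishing dissipation limit]\label{thm3}
Let $(Y,W,P)$ be the solution given by Theorem \ref{thm2}, and put $T_2=\min\{T_0,T_1\}$.

\smallskip\noindent
{\bf Part I (Laminated data).} Let the viscous data satisfy the assumptions of Theorem \ref{thm1} with constants independent of $\e$. Then
\begin{equation}\label{rate}
\sup_{[0,T_2]}\big(\|W^\e-W\|+\|Y^\e-Y\|_{H^1}\big)\le Ce(\e),
\end{equation}
where
\[
e(\e)=\sqrt\e+\|W_0^\e-W_0\|+\|Y_0^\e-Y_0\|+\sqrt\e\,\|\p_zW_0^\e\|.
\]
If $e(\e)\to0$, then $(v^\e,H^\e)\to(v,H)$ in $C([0,T_2];L^p)$ for all $p<\infty$. If $\|\lambda(W_0)\|_{L^\infty}<\lambda_*$, the data \eqref{moll} satisfy all these assumptions for small $\e$.

\smallskip\noindent
{\bf Part II (Current-vortex sheets).} Let $(v_0,H_0)$ be a sheet datum such that
\begin{equation}\label{stab}
|v_0^+-v_0^-|<\lambda_*\big(|H_0^+|+|H_0^-|\big)\qquad\text{on each }\Gamma_i .
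\end{equation}
Then Theorem \ref{thm2} and Part I apply with the data \eqref{moll}. The limit is a piecewise Lipschitz current-vortex sheet with interfaces $y=Y(t,x,z_i)$. For $t\le T_2$, $1\le p<\infty$ and small $\e$,
\begin{equation}\label{rate2}
\|W^\e-W\|+\|Y^\e-Y\|_{H^1}\le C\e^{\frac14},\qquad \|(v^\e-v,H^\e-H)\|_{L^p}\le C\e^{\frac1{4p}} .
\end{equation}
At any time at which $W$ has a nonzero jump, $\liminf_{\e\to0}\e^{-1/4}\|W^\e-W\|>0$. Finally, there are bounded profiles $W_i^b(t,x,\zeta)$, tending uniformly to zero as $|\zeta|\to\infty$, such that
\begin{equation}\label{layer}
\Big\|W^\e-W-\sum_iW_i^b\Big(t,x,\frac{z-z_i}{\sqrt\e}\Big)\Big\|_{L^\infty((0,T_2)\times\T^2)}\longrightarrow0 ,
\end{equation}
where $z-z_i$ is taken in $[-\frac12,\frac12)$. In particular $(v^\e,H^\e)\to(v,H)$ uniformly on compact sets that avoid the sheets.
\end{theorem}

\begin{remark}
Apart from \eqref{stab}, there is no restriction on the size of the jumps, the curvature of the sheets, or the velocity away from them. When $\kappa=1$ and $|H^+|=|H^-|$, condition \eqref{stab} coincides with \eqref{syr}. In other cases it is stronger, and we do not know whether it is necessary.
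\end{remark}

\begin{remark}
Any piecewise $C^1$ current-vortex sheet with $\inf H_1>0$ and graphs as interfaces is a laminated solution. Indeed, \eqref{sys} holds in each strip, and \eqref{jump} says that $N$, $r$ and $P$ are continuous across the interfaces. By uniqueness, such a sheet is the limit in Theorem \ref{thm3}. Reflection also covers a flat channel with $v_2=H_2=0$ and $\p_yv_1=\p_yH_1=0$ on the walls.
\end{remark}

\begin{remark}
The results are local in time, and the viscous data must have layers of width at least of order $\sqrt\e$. We do not treat \eqref{mhd} with the discontinuous datum itself, nor fields that reverse across the sheet. The second rate in \eqref{rate2} is not claimed to be optimal.
\end{remark}

We now describe the proof of Theorem \ref{thm1}. Its plan comes from \cite{WXY}. One first proves conormal energy estimates. One then uses the weaker layer of the pressure to bound its gradient pointwise. The argument closes with an $L^\infty$-type estimate for a convection-diffusion system in which the pressure is a source term.

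Each step has to be changed, because our velocity is not uniformly Lipschitz. In the first step, the flux coordinates remove the large convective term $v\cdot\nabla W$. They are a magnetic version of the von Mises transformation, and the flux function is used in related ways for wall layers in \cite{LXY1,HLY}. The differentiated velocity is then far from divergence free, so we test with $Z^\alpha u-\lambda Z^\alpha B$. This is the cross-helicity multiplier of Trakhinin \cite{Tr1}, used in \cite{CMST} on the two sides of a sharp interface. We observe that in flux coordinates it is divergence free, up to harmless terms, throughout the layer, however fast $\lambda$ varies (Lemma \ref{alg}). In the second step, an exact formula expresses $\p_zP$, up to a small error, through quantities whose normal derivatives reduce to tangential ones (Lemma \ref{press}). In the third step, uniformly local energy estimates in the manner of Kato \cite{Kato}, on the scale $\sqrt\e$, replace the Fokker--Planck kernel of \cite{MR,WXY}.

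Section 2 derives \eqref{sys} and collects the basic inequalities. Section 3 contains the a priori estimates. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections 4, 5 and 6.

\section{Preliminaries}

Differentiating $\psi(t,x,Y)=z$ gives $\p Y=(r,h)$, hence $\p\cdot g=0$. It also shows that the physical gradient becomes $\nabla^W=(\p_x-rh^{-1}\p_z,\,h^{-1}\p_z)$, and that $h\dv v$ becomes $\p\cdot(Ju)=\p\cdot f$. Since $H\cdot\nabla\psi=0$, and by \eqref{psi},
\[
H\cdot\nabla=B_1\p_x,\qquad \p_t+v\cdot\nabla=\p_t+u_1\p_x+w\p_z,\qquad w=(\kappa\e\Delta\psi)\circ\Phi .
\]
Here the left sides are physical operators and the right sides are written in flux coordinates. Applying the second operator to $Y$ gives $\p_tY=N-hw$. This proves \eqref{sys}. We shall use the form
\begin{equation}\label{visc}
\cV^\e(W)=\cK\,a(W):D^2W+Q(W)[DW,DW],\qquad a=h^{-2}JJ^T .
\end{equation}
The matrix $a$ is symmetric and positive definite. The bilinear map $Q(W)$ is smooth in $W$ and independent of $\e$.

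For $U\in\R^4$ we write $U=(U^u,U^B)$. The next identity is the reason for the choice of multiplier.

\begin{lemma}\label{alg}
Let $W,\bar W\in\{B_1>0\}$ and $U=W-\bar W$. Then
\begin{equation}\label{id1}
J(W)\big(U^u-\lambda(\bar W)U^B\big)=f(W)-f(\bar W)+c\,\big(g(W)-g(\bar W)\big).
\end{equation}
Consequently, for every $U\in\R^4$,
\begin{equation}\label{id2}
J(W)\big(U^u-\lambda(W)U^B\big)=f'(W)U+c\,g'(W)U .
\end{equation}
\end{lemma}

\begin{proof}
Bars denote values at $\bar W$. We have $JB=(1,0)=\bar B_1(\bar h,0)$ and $J\bar B=\bar B_1(h,\bar r-r)$. Hence $JU^B=\bar B_1(g-\bar g)$. Next, $Ju=f$ and $J\bar u=\bar f-\bar u_1(g-\bar g)$, so $JU^u=f-\bar f+\bar u_1(g-\bar g)$. Since $\bar\lambda\bar B_1=\bar u_1-c$, this gives \eqref{id1}. Letting $\bar W$ tend to $W$ along a line gives \eqref{id2}.
\end{proof}

\begin{lemma}\label{emb}
With constants independent of $\delta\in(0,1]$,
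\begin{equation}\label{embed}
\|F\|_{L^\infty}\le C[F]_2,\qquad [F]_j\le C\big(\|F\|_j+\|\p_zF\|_j\big),\qquad \delta[F]_j\le C\|F\|_j .
\end{equation}
For $j\ge2$ one has $[F_1F_2]_j\le C[F_1]_j[F_2]_j$. If $W$ takes values in a compact set on which $\Gamma$ is smooth, then $[\Gamma(W)]_j$ is bounded in terms of $[W]_j$.
\end{lemma}

\begin{proof}
After the substitution $z=z_0+\delta\zeta$, the norm $[\,\cdot\,]_j$ is a supremum of $H^j(\T\times(-1,1))$ norms. This gives the first inequality and the product and composition rules. The second inequality follows from
\[
\sup_z\int_\T|F|^2dx\le\|F\|^2+2\|F\|\,\|\p_zF\|,
\]
applied to $Z^\alpha F$. The third follows from the definitions.
\end{proof}

One linear inequality will serve both for derivatives and for differences of solutions.

\begin{lemma}\label{energy}
Let $W,\bar W$ take values in a compact set $\cO\subset\{B_1>0\}$, with $\p_t(W,\bar W)$ and $\p_x(W,\bar W)$ bounded. Suppose that $\bar\lambda=\lambda(\bar W)$ satisfies $|\bar\lambda|\le\lambda_1<1$. Let $\theta\in\{0,1\}$. If $\theta=1$, suppose also that $D(W,\bar W)$ is bounded and $\lambda_1<\lambda_*$. Put
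\[
S=h(W)\begin{pmatrix}I&-\bar\lambda I\\-\bar\lambda I&I\end{pmatrix}.
\]
If
\[
\p_tU+\cA(W)\p_xU-\theta\,\cK a(W):D^2U+(\nabla^W\pi,0)=R,
\]
then
\begin{equation}\label{en}
\frac{d}{dt}\int SU\cdot U+\theta\gamma\|DU\|^2\le C\|U\|\big(\|U\|+\|R\|\big)-2\int J(W)(U^u-\bar\lambda U^B)\cdot\p\pi .
\end{equation}
Here $\gamma>0$ depends only on $\cO,\lambda_1,\kappa$, and $\gamma\le S\le\gamma^{-1}$. The constant $C$ depends also on the stated bounds and on $\|c\|_{W^{1,\infty}}$.
\end{lemma}

\begin{proof}
Multiply by $2SU$ and integrate. The matrices $S$ and $S\cA$ are symmetric, and $\p_tS$ and $\p_x(S\cA)$ are bounded. The pressure gives the last term of \eqref{en}, because $h\nabla^W=J^T\p$. If $\theta=1$, an integration by parts in the diffusion term gives
\[
2\int a_{ij}\,D_iU\cdot S\cK D_jU+O\big(\|U\|\,\|DU\|\big).
\]
As $a$ is symmetric, only the symmetric part of $S\cK$ contributes. This part is
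\[
h\begin{pmatrix}I&-\frac{1+\kappa}{2}\bar\lambda I\\[1mm]-\frac{1+\kappa}{2}\bar\lambda I&\kappa I\end{pmatrix},
\]
which is positive definite exactly when $|\bar\lambda|<\lambda_*$. Young's inequality finishes the proof.
\end{proof}

\section{A priori Estimates}

In this section we omit the superscript $\e$. We set $k=m-3$ and $\lambda_1=(\lambda_0+\lambda_*)/2$. By \eqref{data} and \eqref{embed}, $W_0$ is bounded in terms of $M_0$. Fix $\vartheta\in(0,1)$, depending only on $M_0,\lambda_0,\kappa$, so small that $|W-W_0|\le\vartheta$ implies
\[
B_1\ge\frac1{2M_0},\qquad |\lambda(W)|\le\lambda_1 .
\]
Such $W$ lie in a fixed compact set $\cO\subset\{B_1>0\}$.

\begin{theorem}[A priori estimates]\label{apriori}
Let the data be as in Theorem \ref{thm1}. Suppose that a smooth solution of \eqref{sys} satisfies, on $[0,T]$ with $T\le1$,
\begin{equation}\label{boot}
|W-W_0|\le\vartheta,\qquad \|W\|_m+[W]_k\le M .
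\end{equation}
Then, for $t\le T$,
\begin{gather}
\|W(t)\|_m^2+[W(t)]_k^2+\int_0^t\|DW\|_m^2\,d\tau\le C_0+C(M)\,t,\label{ap1}\\
[\p P(t)]_k+\|\p_tW(t)\|_{L^\infty}\le C(M).\label{ap2}
\end{gather}
The constant $C_0$ depends only on $m,M_0,\lambda_0,\kappa$, and $C(M)$ depends on these and on $M$.
\end{theorem}

We assume \eqref{boot} for the rest of the section, and allow $C$ to depend on $M$.

\subsection{Conormal Energy Estimates}

By a \emph{term of order $n$} we mean a multilinear expression
\[
\delta^p\,\Gamma(W)[Z^{\beta_1}W,\dots,Z^{\beta_l}W],\qquad p\ge0,\quad |\beta_1|+\dots+|\beta_l|\le n,
\]
with $\Gamma$ smooth. By \eqref{embed} and \eqref{boot},
\begin{equation}\label{low}
\|Z^\beta W\|_{L^\infty}\le C\qquad\text{for }|\beta|\le m-5 .
\end{equation}
In a term of order $n\le m+2$, every factor except one of highest order has order at most $\lfloor(m+2)/2\rfloor\le m-5$. This is where $m\ge11$ is used. Such a term is therefore bounded pointwise by $C$ times its highest factor.

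Write $|F|_j=\sum_{|\beta|\le j}|Z^\beta F|$. For $|\alpha|\le j\le m$, applying $Z^\alpha$ to \eqref{sys} gives
\begin{equation}\label{diff}
\p_tZ^\alpha W+\cA\p_xZ^\alpha W-\cK a:D^2Z^\alpha W+Z^\alpha(\nabla^WP,0)=R_\alpha,
\end{equation}
with
\begin{equation}\label{Ralpha}
|R_\alpha|\le C\big(|W|_j+|DW|_j\big).
\end{equation}
Indeed, $R_\alpha$ is a sum of terms of order $j+2$. By \eqref{visc}, none of their factors has order above $j+1$, and a factor of order $j+1$ always has the form $DZ^\beta W$.

\begin{lemma}\label{conormal}
Suppose that $[\p P]_k\le L$ on $[0,T]$. Let $S$ be as in Lemma \ref{energy} with $\bar W=W$, and put $E=\sum_{|\alpha|\le m}\int SZ^\alpha W\cdot Z^\alpha W$. Then
\begin{equation}\label{Em}
\|\p_tW\|_{L^\infty}\le C(M,L),\qquad \frac{dE}{dt}+\gamma\|DW\|_m^2\le C(M,L)\big(1+\|DW\|_m+\|\p P\|_{m-1}\big).
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{sys}, \eqref{visc} and \eqref{low}. The commutator $Z^\alpha\nabla^WP-\nabla^WZ^\alpha P$ is a sum of products
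\[
Z^\beta(h^{-1}J^T)\,Z^{\beta'}\p P,\qquad |\beta|\ge1,\quad |\beta|+|\beta'|\le m .
\]
If $|\beta|\le m-5$, the first factor is bounded. Otherwise $|\beta'|\le4\le k-2$, and the second factor is bounded by $CL$. The commutator thus has $L^2$ norm at most $C(M,L)(1+\|\p P\|_{m-1})$.

Apply Lemma \ref{energy} to \eqref{diff}, with $U=Z^\alpha W$ and $\pi=Z^\alpha P$. It remains to bound
\[
I_\alpha=\int J(Z^\alpha u-\lambda Z^\alpha B)\cdot\p Z^\alpha P .
\]
For $\alpha=0$ we have $|I_0|\le C\|\p P\|$. For $|\alpha|\ge1$, \eqref{id2} gives
\[
J(Z^\alpha u-\lambda Z^\alpha B)=Z^\alpha f+c\,Z^\alpha g-\mathcal C_\alpha,
\]
where
\[
\mathcal C_\alpha=\big(Z^\alpha f-f'(W)Z^\alpha W\big)+c\,\big(Z^\alpha g-g'(W)Z^\alpha W\big).
\]
The two brackets are sums of terms of order $m$ whose factors have order at most $m-1$. As $c$ is Lipschitz, $\|\mathcal C_\alpha\|_1\le C$. Write $Z^\alpha=Z_iZ^{\alpha'}$. Since $\p\cdot f=\p\cdot g=0$,
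\[
I_\alpha=-\int(\p c\cdot Z^\alpha g)\,Z^\alpha P+\int Z_i\mathcal C_\alpha\cdot\p Z^{\alpha'}P .
\]
Finally $\|Z^\alpha P\|\le\|\p Z^{\alpha'}P\|$, so $|I_\alpha|\le C\|\p P\|_{m-1}$. Summing over $\alpha$ proves \eqref{Em}.
\end{proof}

\subsection{Estimates for the Pressure}

Put
\[
G=h^{-1}JJ^T,\qquad F=f'(W)\big(-\cA\p_xW+\cV^\e(W)\big).
\]
The derivative of $f$ with respect to $u$ is $J$. Hence \eqref{sys} gives $\p_tf=F-G\p P$, and therefore
\begin{equation}\label{ell}
\p\cdot(G\p P-F)=0 .
\end{equation}
We introduce the vector
\[
\sigma=(\varpi,\ \p_xP,\ \p_xN,\ \p_xr),\qquad \varpi=(G\p P-F)_2=-\p_tN .
\]
By \eqref{ell} and the constraints, its normal derivative is a tangential derivative:
\begin{equation}\label{sigma}
\p_z\sigma=\p_x\big(-(G\p P-F)_1,\ \p_zP,\ -\p_x(hu_1),\ \p_xh\big).
\end{equation}
Thus $\sigma$ has a weaker layer than $W$. We now show that it determines $\p P$ up to a small error.

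\begin{lemma}\label{press}
There is a sum $\Theta$ of terms of order $2$ such that
\begin{equation}\label{Pz}
\frac{1+r^2}{h}\,\p_zP=\varpi+r\,\p_xP-2u_1\p_xN+(B_1^2-u_1^2)\,\p_xr+\delta\Theta .
\end{equation}
In particular, for smooth matrices $\Gamma_0,\Gamma_1$,
\begin{equation}\label{gradP}
\nabla^WP=\Gamma_0(W)\sigma+\delta\,\Gamma_1(W)\Theta .
\end{equation}
Moreover,
\begin{equation}\label{Pest}
[\p P]_k+[\sigma]_k+\|\p_z\sigma\|\le C,\qquad \|\p P\|_{m-1}\le C\big(1+\|DW\|_m\big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the identity.} We have $(G\p P)_2=-r\p_xP+(1+r^2)h^{-1}\p_zP$, so it suffices to compute $F_2$. Let $\ell=(-r,1)$. Then $\ell\cdot u=N$, $\ell\cdot B=0$, and
\[
N'(W)U=\ell\cdot U^u-hu_1\,\ell\cdot U^B .
\]
Using $\ell\cdot\p_xu=\p_xN+u_1\p_xr$ and $\ell\cdot\p_xB=B_1\p_xr$, we get
\[
N'(W)(-\cA\p_xW)=-2u_1\p_xN+(B_1^2-u_1^2)\p_xr .
\]
The Leibniz rule gives, in the same way,
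\begin{align*}
N'(W)\cV^\e(W)={}&\e\Delta^WN+(1-\kappa)\e u_1\Delta^Wr\\
&+2\e\nabla^Wr\cdot\big(\nabla^Wu_1-\kappa hu_1\nabla^WB_1\big)-w\,\p_zN .
\end{align*}
Every term on the right contains a derivative of $N$ or of $r$. Since $\p_zN=-\p_x(hu_1)$ and $\p_zr=\p_xh$, the full gradients $\p N$ and $\p r$ have the form $\Gamma(W)\p_xW$. The remaining derivative in each term combines with one factor $\delta$ to form $D$, and one factor $\delta$ is left over. So the right side is $\delta\Theta$, which proves \eqref{Pz} and \eqref{gradP}.

\emph{Step 2: from global to local norms.} We claim that, for $2\le j\le k$,
\begin{equation}\label{g2l}
[\p P]_j+[\sigma]_j+\|\p_z\sigma\|_j\le C\big(1+\|\p P\|_{j+1}+\|G\p P\|_{j+1}\big).
\end{equation}
The vector $F$ is a sum of terms of order $2$. Hence
\begin{equation}\label{Fest}
\|F\|_{m-2}\le C,\qquad \|F\|_{m-1}\le C\big(1+\|DW\|_m\big).
\end{equation}
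Since $j+1\le m-2$, \eqref{sigma} shows that $\|\sigma\|_j+\|\p_z\sigma\|_j$ is bounded by the right side of \eqref{g2l}. By \eqref{embed}, so is $[\sigma]_j$. Also $\delta[\Theta]_j\le C\|\Theta\|_j\le C$. Now \eqref{Pz} and the product rule of Lemma \ref{emb} give \eqref{g2l}.

\emph{Step 3: elliptic estimates.} Apply $Z^\alpha$ to \eqref{ell} and test with $Z^\alpha P$. As $G$ is uniformly positive definite,
\begin{equation}\label{ell2}
\|\p Z^\alpha P\|\le C\|Z^\alpha F\|+C\sum_{0<\beta\le\alpha}\big\|Z^\beta G\;Z^{\alpha-\beta}\p P\big\| .
\end{equation}
For $|\alpha|\le6\le m-5$, all the $Z^\beta G$ are bounded by \eqref{low}. Induction gives $\|\p P\|_6+\|G\p P\|_6\le C$. Then \eqref{g2l} gives $[\p P]_5\le C$, so $Z^{\beta'}\p P$ is bounded for $|\beta'|\le3$.

Now let $|\alpha|\le m-1$. In \eqref{ell2}, either $|\beta|\le m-5$ and $Z^\beta G$ is bounded, or $|\alpha-\beta|\le3$ and the other factor is bounded. A second induction yields
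\[
\|\p P\|_j+\|G\p P\|_j\le C\big(1+\|F\|_j\big),\qquad j\le m-1 .
\]
Taking $j=m-1$ and using \eqref{Fest} gives the second estimate in \eqref{Pest}. Taking $j=m-2=k+1$ and using \eqref{g2l} gives the first.
\end{proof}

\subsection{$L^\infty$-Type Estimates}

Lemma \ref{press} bounds the pressure gradient in $[\,\cdot\,]_k$, at the same order as $W$. It can therefore be treated as a source term.

\begin{lemma}\label{local}
For $t\le T$, one has $[W(t)]_k^2\le C_0+Ct$.
\end{lemma}

\begin{proof}
Regard all functions as periodic on $\T\times\R$, and put $\varrho(z)=\delta^{-1}e^{-|z-z_0|/\delta}$. Then $|D\varrho|\le\varrho$. Summation over strips of width $\delta$ shows that $\sup_{z_0}\int\varrho|U|_k^2$ is comparable to $[U]_k^2$, with constants depending only on $k$.

Multiply \eqref{diff} by $2\varrho Z^\alpha W$, integrate, and sum over $|\alpha|\le k$. The matrix $\cA$ is symmetric, $\p_x\cA$ and $Da$ are bounded, and $\varrho$ does not depend on $x$. Using \eqref{Ralpha} with $j=k$, we find for some $\gamma'>0$
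\[
\frac d{dt}\sum_{|\alpha|\le k}\int\varrho|Z^\alpha W|^2+\gamma'\int\varrho|DW|_k^2
\le C\int\varrho\,|W|_k\big(|W|_k+|DW|_k+|\nabla^WP|_k\big).
\]
The term containing $|DW|_k$ is absorbed by Young's inequality. What remains is at most $C([W]_k^2+[\nabla^WP]_k^2)$, which is bounded by \eqref{boot} and \eqref{Pest}. Integrate in time and take the supremum over $z_0$.
\end{proof}

\subsection{Proof of Theorem \ref{apriori}}

By Lemma \ref{press}, Lemma \ref{conormal} applies with $L=C(M)$. This gives \eqref{ap2} and
\[
\frac{dE}{dt}+\gamma\|DW\|_m^2\le C\big(1+\|DW\|_m\big)\le\frac\gamma2\|DW\|_m^2+C .
\]
We have $\gamma\|W\|_m^2\le E\le\gamma^{-1}\|W\|_m^2$, and $\gamma$ does not depend on $M$. Integrating and adding Lemma \ref{local} proves \eqref{ap1}. \qed

\section{Proof of Theorem \ref{thm1}: Uniform Regularity}

For fixed $\e>0$ and smooth data, the two-dimensional system \eqref{mhd} has a unique global smooth solution \cite{ST}. The flux coordinates are smooth as long as $H_1^\e>0$.

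Take $M=M_0+2\sqrt{C_0}$, and choose $T_0\le1$ such that $C(M)T_0\le\min\{C_0,\vartheta/2\}$. Let $T^*$ be the supremum of those $T\le T_0$ for which $H_1^\e>0$ and \eqref{boot} hold on $[0,T]$. By continuity, $T^*>0$. On $[0,T^*)$, Theorem \ref{apriori} gives
\[
\|W^\e\|_m+[W^\e]_k\le2\sqrt{C_0}<M,\qquad |W^\e-W_0^\e|\le\vartheta/2 .
\]
In particular $H_1^\e\ge1/(2M_0)$ up to the time $T^*$. By continuity again, $T^*=T_0$. The bounds of the theorem now follow from \eqref{ap1}, \eqref{ap2} and the choice of $\vartheta$. \qed

\section{Proof of Theorem \ref{thm2}: The Ideal System}

We begin with an $L^2$ stability estimate in flux coordinates.

\begin{lemma}\label{stability}
Let $W,\bar W$ take values in a compact subset of $\{B_1>0\}$ and satisfy the constraints $\p\cdot f=\p\cdot g=0$. Assume that $\p_t(W,\bar W)$, $\p_x(W,\bar W)$ and $\p(P,\bar P)$ are bounded on $[0,T]$, and that $|\lambda(\bar W)|\le\lambda_1<1$. Put $U=W-\bar W$.

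\smallskip\noindent
{\rm(i)} Suppose that $(W,P)$ and $(\bar W,\bar P)$ solve the first equation of \eqref{sys} with the same $\e>0$. Suppose also that $\lambda_1<\lambda_*$ and that $D(W,\bar W)$ and $D^2(W,\bar W)$ are bounded. Then
\[
\sup_{[0,T]}\|U\|^2+\int_0^T\|DU\|^2dt\le C\|U(0)\|^2 .
\]
{\rm(ii)} Suppose instead that they solve this equation with right sides $R$ and $\bar R$ in place of $\cV^\e$. Then
\[
\sup_{[0,T]}\|U\|^2\le C\|U(0)\|^2+C\int_0^T\big(\|R\|^2+\|\bar R\|^2\big)dt .
\]
The constants depend only on $T$, $\kappa$, $\|c\|_{W^{1,\infty}}$ and the stated bounds.
\end{lemma}

\begin{proof}
Let $\pi=P-\bar P$, normalized to have mean zero. In case (i) put $\theta=1$ and $X=|U|+|DU|$. In case (ii) put $\theta=0$ and $X=|U|+|R|+|\bar R|$. Subtracting the equations gives
\[
\p_tU+\cA(W)\p_xU-\theta\cK a(W):D^2U+(\nabla^W\pi,0)=O(X)
\]
pointwise. By \eqref{id1} and the constraints, the pressure term in \eqref{en} satisfies
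\[
\Big|\int J(W)(U^u-\bar\lambda U^B)\cdot\p\pi\Big|=\Big|\int\pi\,\p c\cdot\big(g(W)-g(\bar W)\big)\Big|\le C\|\pi\|\,\|U\| .
\]

We claim that $\|\pi\|\le C\|X\|$. Both solutions satisfy \eqref{ell}, with $R$ or $\bar R$ in place of $\cV^\e$ in case (ii). Writing $G=G(W)$ and subtracting, we get
\[
\p\cdot(G\p\pi)=\p\cdot\big(\Gamma_2(W)\p_xU+\theta\,\Gamma_3(W):D^2U+O(X)\big),
\]
with $\Gamma_2,\Gamma_3$ smooth. Let $\phi\in H^1(\T^2)$ solve $-\p\cdot(G\p\phi)=\pi$. Then $\|\p\phi\|\le C\|\pi\|$. Let $Z=Z_1$, or $Z=Z_2$ if $\theta=1$. In either case $ZG$ is bounded, and
\[
-\p\cdot(G\p Z\phi)=Z\pi+\p\cdot\big((ZG)\p\phi\big).
\]
Test this with $Z\phi$, using difference quotients, and note that $\|Z^2\phi\|\le\|\p Z\phi\|$. We obtain $\|Z\p\phi\|\le C\|\pi\|$. One integration by parts in each of the first two terms below now gives
\[
\|\pi\|^2=\int G\p\pi\cdot\p\phi=\int\big(\Gamma_2\p_xU+\theta\,\Gamma_3:D^2U+O(X)\big)\cdot\p\phi\le C\|X\|\,\|\pi\| .
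\]
This proves the claim.

Lemma \ref{energy} therefore yields
\[
\frac d{dt}\int SU\cdot U+\theta\gamma\|DU\|^2\le C\|U\|\,\|X\| .
\]
Both assertions follow from Young's and Gronwall's inequalities.
\end{proof}

The system \eqref{sys} is invariant under translations in $z$. This lets us show that the dissipative terms are small in $L^2$, although they have size one in the layer.

\begin{lemma}\label{small}
The solutions of Theorem \ref{thm1} satisfy
\[
\int_0^{T_0}\|\cV^\e(W^\e)\|^2dt\le C\e\big(1+\|\p_zW_0^\e\|^2\big).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{stability}(i) to $W^\e(t,x,z+s)$ and $\bar W=W^\e$. Divide by $s^2$ and let $s\to0$. This gives
\[
\sup_{[0,T_0]}\|\p_zW^\e\|^2+\int_0^{T_0}\|D\p_zW^\e\|^2dt\le C\|\p_zW_0^\e\|^2 .
\]
By \eqref{visc} and \eqref{low}, $|\cV^\e(W^\e)|\le C\delta\big(1+|\p_zW^\e|+|D\p_zW^\e|\big)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{approx}
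Let $(Y_0,W_0)$ be a laminated datum with $\|\lambda(W_0)\|_{L^\infty}<\lambda_*$. For small $\e$, the data \eqref{moll} satisfy the assumptions of Theorem \ref{thm1} with fixed constants, and
\begin{equation}\label{e}
e(\e)\le C\delta+C\sup_{|\xi|\le\delta}\|W_0(\cdot+\xi)-W_0\|\longrightarrow0 .
\end{equation}
\end{lemma}

\begin{proof}
Convolution preserves the constraints, the relation $\p Y=(r,h)$, and the upper and lower bounds on $h$. So the physical data are smooth and divergence free, and $H_0^\e$ has mean $(1,0)$. Place the derivatives $\p_x$ on $(f,g)(W_0)$ and the derivatives $\delta\p_z$ on $\chi_\delta$. This gives $\|Z^\alpha W_0^\e\|_{L^\infty}\le C$ for $|\alpha|\le m$. Since $\lambda=f_1+cg_1$ and $c$ is Lipschitz, $|\lambda(W_0^\e)|\le\|\lambda(W_0)\|_{L^\infty}+C\delta$. Finally, \eqref{e} follows from $\int\chi=1$ and $\int\p_z\chi=0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm2}.}
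\emph{Existence.} Take $\kappa=1$, so that $\lambda_*=1$, and solve \eqref{mhd} with the data \eqref{moll}. By Lemma \ref{approx}, Theorem \ref{thm1} applies on a fixed interval $[0,T_1]$. Lemmas \ref{stability}(ii) and \ref{small} give
\[
\sup_{[0,T_1]}\|W^\e-W^{\e'}\|\le C\big(e(\e)+e(\e')\big).
\]
Hence $W^\e\to W$ in $C([0,T_1];L^2)$. By \eqref{unif}, the functions $\p_tW^\e$ and $\p_x^j(W^\e,\p P^\e)$, $j\le m-5$, are bounded in $L^\infty$. Along a subsequence they converge weakly-$*$. We also have $|w^\e|\le C\delta$. So the $Y^\e$ are uniformly Lipschitz and converge uniformly to a function $Y$ with $\p Y=(r,h)$ and $\p_tY=N$. In the first equation of \eqref{sys}, $\cV^\e(W^\e)\to0$ in $L^2$, and each nonlinear term on the left is the product of a strongly and a weakly convergent factor. Thus $(Y,W,P)$ is a laminated solution, and $|\lambda(W)|\le\lambda_1<1$.

To return to physical variables, write
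\begin{equation}\label{phys}
(v^\e,H^\e)-(v,H)=(W^\e-W)\circ(\Phi^\e)^{-1}+\big(W\circ(\Phi^\e)^{-1}-W\circ\Phi^{-1}\big).
\end{equation}
The maps $\Phi^\e$ are uniformly bi-Lipschitz and converge uniformly. So the first term tends to zero in $C([0,T_1];L^2)$. The second does too, as one sees by approximating $W$ in $C([0,T_1];L^2)$ by continuous functions. We may therefore pass to the limit in the weak form of \eqref{mhd}, which gives \eqref{ideal}.

\emph{Uniqueness.} Apply Lemma \ref{stability}(ii) with $R=\bar R=0$, taking for $\bar W$ the solution just constructed. This determines $W$. The equations then determine $Y$ and $\p P$.

\emph{Proof of \eqref{trans}.} The identities \eqref{sigma} and \eqref{gradP} hold for the limit, with $\delta=0$. The bounds on $\p_x^j(W,\p P)$ show that $\sigma$, $\p_x\sigma$, $\p_z\sigma$ and $\p_x\p_z\sigma$ are bounded. For almost every $z$, the function $W(\cdot,\cdot,z)$ solves the symmetric hyperbolic system
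\begin{equation}\label{line}
\p_tW+\cA(W)\p_xW+\big(\Gamma_0(W)\sigma(t,x,z),0\big)=0
\end{equation}
in the variables $(t,x)$. Hence $U=W(\cdot,\cdot,z)-W(\cdot,\cdot,z')$ satisfies
\[
\big\|\p_tU+\cA(W(\cdot,\cdot,z))\p_xU\big\|_{H^1(\T)}\le C\big(\|U\|_{H^1(\T)}+|z-z'|\big).
\]
The $H^1(\T)$ energy estimate and Gronwall's inequality give \eqref{trans}. \qed

\section{Proof of Theorem \ref{thm3}: Vanishing Dissipation Limit}

\noindent{\bf Proof of Part I.}
Apply Lemma \ref{stability}(ii) to $W^\e$ and the ideal solution $\bar W=W$, with $R=\cV^\e(W^\e)$ and $\bar R=0$. By Lemma \ref{small}, $\|W^\e-W\|\le Ce(\e)$. Next,
\[
\p(Y^\e-Y)=(r^\e-r,\,h^\e-h),\qquad \p_t(Y^\e-Y)=N^\e-N+O(\delta).
\]
This proves \eqref{rate}. If $e(\e)\to0$, the uniformly Lipschitz functions $Y^\e$ converge uniformly. Then \eqref{phys} gives convergence in $L^2$, and the $L^\infty$ bound gives it in every $L^p$ with $p<\infty$. The last assertion is Lemma \ref{approx}. \qed

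\medskip
\noindent{\bf Proof of Part II.}
\emph{Step 1: choice of $c$.} On $\Gamma_i$, the vectors $v_0^+-v_0^-$ and $H_0^\pm$ are multiples of $(1,r)$. Thus \eqref{stab} says that $|u_1^+-u_1^-|<\lambda_*(B_1^++B_1^-)$, where $\pm$ denotes the initial traces at $z=z_i\pm0$. Set
\[
c_i(x)=\frac{B_1^-u_1^++B_1^+u_1^-}{B_1^++B_1^-}.
\]
Then $|u_1^\pm-c_i|<\lambda_*B_1^\pm$ on $\T$. Choose smooth cutoffs $0\le\chi_i(z)\le1$ with disjoint supports and $\chi_i(z_i)=1$. Define $c=u_{0,1}+\chi_i(z)(c_i-u_1^\pm)$ on the part of the support of $\chi_i$ where $\pm(z-z_i)>0$, and $c=u_{0,1}$ elsewhere. This function is continuous and piecewise smooth, hence Lipschitz. If the supports are thin enough, then $\|\lambda(W_0)\|_{L^\infty}<\lambda_*$. So Theorem \ref{thm2} and Part I apply.

By \eqref{trans} and the bounds on $\p_tW$ and $\p_xW$, the solution $W$ is Lipschitz in each strip. The relations $\p_tY=N$ and $\ell\cdot B=0$, together with the continuity of $N$, $r$ and $P$ in $z$, give \eqref{jump}.

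\emph{Step 2: rates.} As $W_0$ is piecewise Lipschitz, \eqref{e} gives $e(\e)\le C\delta^{1/2}$. This is the first estimate in \eqref{rate2}.

For the second, fix $t$ and put $d(x)=\sup_z|Y^\e-Y|$. Then $\|d\|_{L^1(\T)}\le C\|Y^\e-Y\|_{H^1}\le C\e^{1/4}$. The flux functions satisfy $|\psi^\e-\psi|\le Cd(x)$. Hence the last term of \eqref{phys} is $O(d(x))$, except on a set of $y$ of measure $O(d(x))$, where it is bounded. The $L^1$ norm of \eqref{phys} is therefore $O(\e^{1/4})$. Interpolation with the $L^\infty$ bound completes the proof of \eqref{rate2}.

Suppose that $W(t)$ has a nonzero jump at $z_i$. Then the jump is at least some $j_0>0$ for all $x$ in an interval. For each such $x$, the value $W^\e(t,x,z_i)$ differs by at least $j_0/2$ from one of the two traces. Since $|\p_zW^\e|\le C/\delta$, we have $|W^\e-W|\ge j_0/4$ on a $z$-interval of length $\delta/C$. Thus $\|W^\e-W\|\ge\delta^{1/2}/C$ for small $\e$.

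\emph{Step 3: the layer equation.} For $z_*\in\T$, consider on $[0,T_2]\times\T\times\R$ the system
\begin{equation}\label{prandtl}
\p_t\cW+\cA(\cW)\p_x\cW+\big(\Gamma_0(\cW)\sigma(t,x,z_*),0\big)=\cV_0(\cW).
\end{equation}
Here $\sigma$ belongs to the ideal solution, and $\cV_0$ is \eqref{visc} with $D$ replaced by $(0,\p_\zeta)$. We consider solutions with values in a compact subset of $\{B_1>0\}$ and with $\p_t\cW$, $\p_x\cW$, $\p_\zeta\cW$, $\p_\zeta^2\cW$ bounded.

Such a solution is determined by its initial value. Indeed, the difference $U$ of two of them satisfies
\[
\p_tU+\cA(\cW)\p_xU-\cK a_{22}(\cW)\p_\zeta^2U=O\big(|U|+|\p_\zeta U|\big),
\]
and an energy estimate with the weight $e^{-|\zeta|}$ gives $U=0$. By \eqref{line}, the one-sided traces $W(t,x,z_*\pm0)$ are solutions of \eqref{prandtl} that do not depend on $\zeta$.

Let $z^\e\to z_*$ along a sequence $\e\to0$, and put $\cW^\e(t,x,\zeta)=W^\e(t,x,z^\e+\delta\zeta)$. By \eqref{unif}, a subsequence converges locally uniformly, together with its derivatives in $(x,\zeta)$ up to order two. By \eqref{Pest}, $\sigma^\e$ and $\p_z\sigma^\e$ are bounded in $L^\infty(0,T_2;L^2)$. Moreover $\sigma^\e\rightharpoonup\sigma$, because $W^\e\to W$ and, by \eqref{sys}, $\p P^\e\rightharpoonup\p P$. Since $H^1$ in $z$ embeds in $C^{1/2}$, it follows that
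\[
\sigma^\e(t,x,z^\e+\delta\zeta)\rightharpoonup\sigma(t,x,z_*)\qquad\text{weakly in }L^2_{\rm loc}.
\]
Formula \eqref{gradP} is linear in $\sigma^\e$, and $\Theta$ is bounded. Hence every limit of $\cW^\e$ solves \eqref{prandtl}.

\emph{Step 4: proof of \eqref{layer}.} Take first $z^\e=z_i$. The rescaled data converge to the profile $\cW_{i,0}$ given by
\[
(f,g)(\cW_{i,0})=(1-\Xi(\zeta))\,(f,g)(W_0^-)+\Xi(\zeta)\,(f,g)(W_0^+),\qquad \Xi(\zeta)=\int_{\zeta'<\zeta}\chi(x',\zeta')\,dx'd\zeta' .
\]
By uniqueness, the whole family $W^\e(t,x,z_i+\delta\zeta)$ converges locally uniformly to a solution $\cW_i$ of \eqref{prandtl}. The translates $\cW_i(t,x,\zeta+\zeta_n)$ with $\zeta_n\to\pm\infty$ are precompact. Their limits solve \eqref{prandtl} with the datum $W_0^\pm$, so they equal $W(t,x,z_i\pm0)$. Thus
\[
W_i^b=\cW_i-W(t,x,z_i\pm0),\qquad \pm\zeta>0,
\]
tends uniformly to zero as $|\zeta|\to\infty$.

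Now take any sequence of points $(t^\e,x^\e,z^\e)$ with $z^\e$ off the interfaces. After passing to a subsequence, one of two cases occurs.

In the first case, $(z^\e-z_i)/\delta$ is bounded for some $i$. The remainder in \eqref{layer} at these points then tends to zero, by the convergence to $\cW_i$.

In the second case, $|z^\e-z_i|/\delta\to\infty$ for every $i$, and $z^\e$ converges to some $z_*$ within one strip. The rescaled data then converge to the trace of $W_0$ at $z_*$ from that strip, which does not depend on $\zeta$. By Step 3, $\cW^\e$ converges to the corresponding trace of $W$. All the profiles $W_i^b$ tend to zero at these points, so the remainder again tends to zero.

This proves \eqref{layer}. Since $Y^\e\to Y$ uniformly, $(v^\e,H^\e)$ converges uniformly on compact sets that avoid the sheets. \qed

\end{document}
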